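\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Nm}{Nm}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\scE}{\mathcal{E}}
\newcommand{\scV}{\mathcal{V}}
\newcommand{\scO}{\mathcal{O}}
\newcommand{\mft}{\mathfrak{t}}

\title{Extremal metrics on fibrations with singular fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}

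\begin{document}

\begin{abstract}
Let $X\to B$ be a flat morphism of projective manifolds which is relatively canonically polarised or Calabi--Yau. We prove that $X$ carries extremal K\"ahler metrics in classes with sufficiently small fibres, provided a log twisted Mabuchi functional on $B$ is coercive relative to a torus. The base may have any dimension and the singular fibres are arbitrary. The same holds for Fano fibres whose Mabuchi functionals are uniformly coercive. For fibrations of these types, this removes from the theorem of Dervan--Sektnan the assumption that the map is a submersion.

When the fibres are semi-log canonical or Calabi--Yau we also prove a converse: the Mabuchi functional of $X$ is uniformly coercive in the adiabatic limit exactly when the functional on $B$ is coercive.
\end{abstract}

\maketitle

\section{Introduction}

It is rarely possible to decide directly whether a K\"ahler class contains an extremal metric, or more specially a metric of constant scalar curvature (cscK). Fibred manifolds offer a way in: when the fibres are small, one hopes to split the question into one about the fibres and one about the base. Most fibrations met in algebraic geometry have singular fibres, and the purpose of this paper is to carry out the splitting in their presence.

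The classical constructions concern holomorphic submersions. Hong treated projective bundles \cite{hong}. Fine treated submersions $(X,H)\to(B,L)$ whose fibres are cscK with discrete automorphism group, over a base with a cscK metric twisted by the Weil--Petersson form \cite{fine}. For such submersions, Dervan--Sektnan proved that a twisted extremal metric on $B$, whose extremal field lifts to $X$, yields extremal metrics in $rL+H$ for $r\gg0$ \cite{DS}. Later work allows fibres with continuous automorphisms \cite{DS2} and semistable fibres \cite{ortu}. All of these arguments perturb an approximate solution whose construction needs every fibre to be smooth.

With singular fibres, the results known to us are of two kinds. Jian--Shi--Song produced cscK metrics near the canonical class when $K_X$ is semiample \cite{JSS}. The others have a curve as base. Hattori settled the case of Calabi--Yau fibrations over curves \cite{hattori-cy}, and gave a sufficient numerical condition for canonically polarised ones \cite[Theorem 8.19]{hattori-j}. Sj\"ostr\"om Dyrefelt recently treated the Lefschetz fibrations of sufficiently positive pencils \cite{SD}. These proofs bound the entropy and energy parts of the Mabuchi functional separately, and so cannot make use of a general twisted cscK metric on a base of higher dimension.

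In this paper a \emph{fibration} $\pi:(X,H)\to(B,L)$ is a surjective morphism of projective manifolds whose fibres are connected and all of dimension $m\geq1$, with $L$ ample and $H$ relatively ample. Thus $\pi$ is flat. We say it has \emph{Einstein type} if
$$c_1(K_{X/B})=\lambda c_1(H)+\pi^*\theta\qquad\text{for some }\lambda\in\R,\ \theta\in H^{1,1}(B,\R).$$
The smooth fibres are then canonically polarised, Calabi--Yau or Fano according to the sign of $\lambda$. The Weil--Petersson, or CM, class is
$$\alpha=\theta+\lambda\,\frac{\pi_*(c_1(H)^{m+1})}{(m+1)\,H^m\cdot X_b}.$$
We let $\M_\pi$ be the $\alpha$-twisted Mabuchi functional of $(B,L)$, with entropy measured against the pushforward of a volume form on $X$. If the fibres have semi-log canonical (slc) singularities, in particular if they are smooth, then coercivity of $\M_\pi$ is equivalent to that of the usual twisted Mabuchi functional $\M_\alpha$. Precise definitions are in Section \ref{sec:mabuchi}.

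\begin{theorem}\label{thm:main}
Let $(X,H)\to(B,L)$ be a fibration of Einstein type. If $\lambda<0$, assume that its smooth fibres are uniformly coercive. Let $T$ be a compact torus, possibly trivial, which acts compatibly on $(X,H)$ and $(B,L)$, with finite kernel on $B$. If $\M_\pi$ is coercive relative to $T$, then $(X,rL+H)$ admits an extremal metric for all $r\gg0$.
\end{theorem}

The metric is cscK exactly when the Futaki invariant vanishes, and in particular when $T$ is trivial. For $\lambda\geq0$ nothing is assumed about the singular fibres, which may be reducible or non-reduced. In terms of metrics on the base, we obtain:

\begin{corollary}\label{cor:metric}
Suppose that $\lambda\geq0$ and that all fibres are slc. If $(B,L)$ admits a cscK metric twisted by a K\"ahler form in the class $\alpha$, then $(X,rL+H)$ admits a cscK metric for all $r\gg0$.
\end{corollary}

Theorem \ref{thm:main} goes beyond \cite{DS} in allowing singular fibres, and beyond \cite{hattori-j,hattori-cy,SD} in allowing any base and a torus of symmetries. It does not contain the theorem of \cite{DS}, where the polarisation on the fibres is arbitrary; we do not treat such polarisations. In the Fano case, the assumption on the fibres is known to follow from their K-stability when $B$ is a curve \cite{PT}, and otherwise we keep it as a hypothesis.

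The proof is variational. To a metric on $X$ we attach a metric on $B$ by pushing forward its volume form, and we compare the two Mabuchi functionals, with an error that is a small multiple of the entropy. The difficulty is an energy term which is a priori of order $r$, and which has to be determined at order one. Two estimates, both valid across singular fibres, make this possible. The first shows that a potential is close to its fibrewise maximum, at a distance controlled by entropy. The second provides a supersolution of the J-equation which remains one after adding any semipositive form from the base.

Several ideas are borrowed. Regarding the Mabuchi functional as a function of the volume form is due to Berman \cite{berman}, and was developed by Boucksom--Jonsson \cite{BJ}. The J-equation was applied to adiabatic classes in \cite{JSS,hattori-j,hattori-cy,SD}. Fong--Liu use the Mabuchi functional in collapsing classes to study convergence of cscK metrics \cite{FL}.

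\subsection{A converse}
Dervan--Ross showed that twisted K-semistability of the base is necessary for adiabatic K-semistability \cite{DR}. Our comparison also runs in this direction, and shows that the hypothesis on the base is the right one.

\begin{theorem}\label{thm:converse}
Let $(X,H)\to(B,L)$ be a fibration of Einstein type, with uniformly coercive smooth fibres if $\lambda<0$. Suppose that $\lambda=0$ or that all fibres are slc. The following are equivalent:
\begin{enumerate}[(i)]
\item $\M_\pi$ is coercive;
\item there is a $\sigma>0$ such that, for all small $s>0$, the Mabuchi functional of $(X,L+sH)$ is bounded below by $\sigma I-C_s$ for some constant $C_s$, where $I$ is Aubin's functional.
\end{enumerate}
\end{theorem}

For $\lambda=0$ and $B$ a curve, this is the analytic counterpart of Hattori's characterisation of uniform adiabatic K-stability \cite{hattori-cy}.

\subsection{Examples}
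The hypotheses can be checked for families of hypersurfaces.

\begin{corollary}\label{cor:example}
Let $(B,L)$ be a cscK manifold of dimension $n\leq m(m+1)/2$, let $kL$ be very ample, and let $d\geq m+2$. A general divisor $X\subset B\times\pr^{m+1}$ in $|kL\boxtimes\scO(d)|$ admits a cscK metric in $rL+\scO(1)$ for all $r\gg0$.
\end{corollary}

These fibrations always have singular fibres. If $B=\pr^n$ with $n\geq2$ and $k\leq n$, then $K_X$ is not nef and $X$ is not Fano. The first cases are the fourfolds of bidegree $(1,d)$ and $(2,d)$ in $\pr^2\times\pr^3$ with $d\geq4$.

\vspace{3mm}\noindent{\bf Outline:} Section \ref{sec:prelims} collects the facts we use about fibrations and energy functionals. Section \ref{sec:estimates} proves the estimates across singular fibres. These are combined in Section \ref{sec:comparison} to compare the functionals on $X$ and $B$, and the results above are deduced in Section \ref{sec:proofs}.

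\vspace{3mm}\noindent{\bf Notation:} We write $n=\dim B\geq 1$, $N=n+m$, $s=1/r$ and $dd^c=\frac{i}{2\pi}\partial\bar\partial$. Pullbacks from $B$ are suppressed. Constants $C$, and those implicit in $O(\cdot)$, depend neither on $s$ nor on the potentials considered, while $C_s$ may depend on $s$. Throughout, $s$ is small.

\section{Preliminaries}\label{sec:prelims}

\subsection{Fibrations}
Let $B^o\subset B$ be the Zariski open set over which $\pi$ is a submersion, and put $V_F=H^m\cdot X_b$. Replacing $H$ by $k(H+k'L)$ leaves $\alpha$ unchanged and only reparametrises the rays spanned by the classes $rL+H$. We therefore assume that $H$ is very ample.

Fix K\"ahler forms $\omega_X\in c_1(H)$ and $\omega_B\in c_1(L)$, and set
$$\omega_s=\omega_B+s\,\omega_X.$$
Fix smooth closed $(1,1)$-forms $\eta\in c_1(K_B)+\theta$ and $\beta\in\pi_*(c_1(H)^{m+1})/((m+1)V_F)$, so that $[\eta+\lambda\beta]=c_1(K_B)+\alpha$. Let $\mu_0$ be the probability volume form on $X$ with $\Ric\mu_0=-\lambda\omega_X-\eta$, and put $\nu_0=\pi_*\mu_0$. All of these are taken $T$-invariant.

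Since the fibres have dimension $m$, over a neighbourhood $U$ of any point of $B$ we can find $m+1$ sections of $H$ without common zero. They define a map
$$p:\pi^{-1}(U)\to\pr^m\times U$$
which is proper with finite fibres, hence a branched cover. If $\tau$ is the pullback of the Fubini--Study form, then $\omega_X=\tau+dd^cg$ for a smooth function $g$. We fix a finite cover of $B$ by such sets $U_i$, shrunk so that $p_i,\tau_i,g_i$ extend beyond their closures. As $\tau_i^{m+1}=0$, over $U_i$ we have
\begin{equation}\label{eq:local}
\omega_X^{m+1}=dd^c(g_iS_i),\qquad S_i=\sum_{j=0}^m\omega_X^j\wedge\tau_i^{m-j},\qquad 0\leq S_i\leq C\omega_X^m.
\end{equation}
The fibre integral of $g_iS_i$ is bounded. Hence, as is well known,
\begin{equation}\label{eq:beta}
\pi_*\omega_X^{m+1}=(m+1)V_F(\beta+dd^cf)\qquad\text{with }f\in L^\infty(B).
\end{equation}

\begin{lemma}\label{lem:density}
The density $G=\nu_0/\omega_B^n$ is bounded below by a positive constant and lies in $L^q$ for some $q>1$. If all fibres are slc, it lies in $L^q$ for every $q<\infty$.
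\end{lemma}

\begin{proof}
The function $j=\omega_X^m\wedge\omega_B^n/\mu_0$ is locally comparable to the sum of the squared moduli of the maximal minors of $d\pi$, and $G(b)=\int_{X_b}j^{-1}\omega_X^m$. This gives the lower bound. By Jensen's inequality $\int_BG^q\omega_B^n\leq C\int_Xj^{1-q}\mu_0$, which is finite for $q$ near $1$.

The last statement is due to Glazer--Hendel--Sodin over number fields \cite{GHS}; here is a proof over $\C$. For an integer $q$, the $q$-fold fibre product $Y$ of $X$ over $B$ is Gorenstein and flat over $B$, with slc fibres \cite{opstall}. Such a family over a smooth base is slc, and each of its log canonical centres dominates the base \cite[Theorem 4.54, Corollary 4.56]{kollar}. As $Y$ is smooth over $B^o$, it is klt. Now $\int_BG^q\omega_B^n$ is the mass of the measure on $Y$ defined by a smooth metric on $K_Y$, and this is finite on a klt variety.
\end{proof}

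\subsection{Energy functionals}
Let $(Y,\omega)$ be a compact K\"ahler manifold of dimension $\ell$ and volume $V$. For bounded $\omega$-psh functions put $\omega_u=\omega+dd^cu$, $\MA(u)=V^{-1}\omega_u^\ell$, and
$$I(u,v)=\int(u-v)(\MA(v)-\MA(u)),\qquad I(u)=I(u,0).$$
A \emph{mixed measure} is one of the form $V^{-1}\omega_{w_1}\wedge\dots\wedge\omega_{w_\ell}$.

For a closed $(1,1)$-form $\chi$, let $E$ and $E_\chi$ be the functionals vanishing at $0$ with differentials $\MA(u)$ and $\ell V^{-1}\chi\wedge\omega_u^{\ell-1}$. Set
$$J_\chi=E_\chi-c_\chi E,\qquad c_\chi=\ell V^{-1}[\chi]\cdot[\omega]^{\ell-1}.$$
Recall that $E$ is concave, and that changing $\chi$ within its class changes $J_\chi$ by a bounded amount. Moreover
\begin{equation}\label{eq:IJ}
E_{\omega_v}(u)-E_{\omega_v}(v)=(\ell+1)(E(u)-E(v))-\int(u-v)\MA(u).
\end{equation}
In particular $J_\omega(u)=E(u)-\int u\MA(u)$, which is comparable to $I(u)$.

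Suppose a compact torus $T$ acts in a Hamiltonian way. For $\xi\in\mft$ and invariant $u$, let $h_{\xi,u}$ be the Hamiltonian of $\xi$ for $\omega_u$ with mean zero. Its range does not depend on $u$. Let $E^\xi$ be the functional vanishing at $0$ with differential $h_{\xi,u}\MA(u)$.

If $\pm\chi\leq C\omega$ and $|h_{\xi,0}|\leq C$, integrating along a segment shows that each $\Phi\in\{E,E_\chi,J_\chi,E^\xi\}$ satisfies
\begin{equation}\label{eq:lip}
|\Phi(u)-\Phi(v)|\leq C'\max_\mu\int|u-v|\,d\mu.
\end{equation}
Here $\mu$ runs over the mixed measures of $0,u,v$, and $C'$ depends only on $C$ and $\ell$.

By \cite[Theorem 1.8, Lemma 1.9]{BBEGZ}, with $\gamma=2^{-\ell}$ and constants depending only on $\ell$,
\begin{gather}
I(u,w)\leq C\,(I(u,v)+I(v,w)),\label{eq:triangle}\\
V^{-1}\!\int d(u-v)\wedge d^c(u-v)\wedge\omega_w^{\ell-1}\leq C\,I(u,v)^{2\gamma}(I(u,w)+I(v,w))^{1-2\gamma}.\label{eq:dirichlet}
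\end{gather}
Also, $I$ of a convex combination of potentials is at most $\ell+1$ times their largest $I$. The following consequences are standard.

\begin{lemma}\label{lem:holder}
Let $K\geq1$ and $0<\epsilon\leq1$. Let $u,v,w,w'$ be potentials with $I\leq K$, let $\mu,\mu'$ be mixed measures of such potentials, and suppose $I(u,v)\leq\epsilon K$.
\begin{enumerate}[(i)]
\item With $C$ depending only on $\ell$,
$$\Big|\int(u-v)\,d(\mu-\mu')\Big|+\Big|\int(w-w')(\MA(u)-\MA(v))\Big|\leq C\epsilon^\gamma K.$$
\item If also $|\int(u-v)\MA(v)|\leq\epsilon K$, then $\int|u-v|\,d\mu\leq C\epsilon^\gamma K$, with $C$ depending on $(Y,\omega)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Telescoping and integrating by parts, both integrals in (i) become sums of terms $\pm V^{-1}\int d(u-v)\wedge d^c(w_0-w_\ell)\wedge\omega_{w_1}\wedge\dots\wedge\omega_{w_{\ell-1}}$. Apply Cauchy--Schwarz, bound the product of forms by a multiple of $\omega_{\bar w}^{\ell-1}$ with $\bar w$ the average of $w_1,\dots,w_{\ell-1}$, and use \eqref{eq:triangle} and \eqref{eq:dirichlet}.

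For (ii), part (i) bounds the mean of $u-v$ against $\MA(0)$, and \eqref{eq:dirichlet} bounds its gradient. The Poincar\'e inequality gives the claim for $\mu=\MA(0)$. Now put $z=\max(u,v)$. Then $|u-v|=(z-u)+(z-v)$ and $I(z,u)+I(z,v)=I(u,v)$, so (i) transfers the bound to any $\mu$.
\end{proof}

We say that $w$ has \emph{size} at most $K$ if $I(w)+|\sup w|\leq K$, and we use the same term for mixed measures of such potentials. For $w$ and $\mu$ of size at most $K$, with $K\geq1$, part (i) gives $\int|w|\,d\mu\leq CK$.

We mark functionals on $(X,\omega_s)$, $(B,\omega_B)$ and $(X_b,\omega_X)$ by subscripts $s$, $B$ and $b$. The last bound is uniform on $(X,\omega_s)$, since $\omega_s\leq\omega_1$ and $\MA_s(0)\leq C\mu_0$. From now on $\gamma=2^{-N}$.

\begin{lemma}\label{lem:geodesic}
For smooth K\"ahler potentials $u_0,u_1$ on $Y$ there is a bounded function $\dot u\leq u_1-u_0$ such that
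$$E(u_1)-E(u_0)=\int\dot u\,\MA(u_0),\qquad E_\chi(u_1)-E_\chi(u_0)\geq\frac\ell V\int\dot u\,\chi\wedge\omega_{u_0}^{\ell-1}$$
for every closed $\chi\geq0$. For every submanifold $Z$, the energy of the restrictions satisfies $E_Z(u_1)-E_Z(u_0)\geq\int_Z\dot u\,\MA_Z(u_0)$.
\end{lemma}

\begin{proof}
Take for $\dot u$ the initial velocity of the $C^{1,1}$ geodesic $u_t$ from $u_0$ to $u_1$ \cite{xchen,CTW}. The function $u_t$ is convex in $t$, and $E(u_t)$ is affine. Since $u_t$ is a subgeodesic, $E_\chi(u_t)$ and $E_Z(u_t)$ are convex; see \cite[Section 3]{BB}.
\end{proof}

\subsection{Mabuchi functionals}\label{sec:mabuchi}
The entropy $\Ent(\mu|\mu')=\int\log(d\mu/d\mu')\,d\mu$ of probability measures satisfies
\begin{equation}\label{eq:legendre}
\int f\,d\mu\leq\Ent(\mu|\mu')+\log\int e^fd\mu'.
\end{equation}
By positivity of Tian's invariant, $\int e^{a(\sup u-u)}d\mu_0\leq C$ for some $a>0$ and all $\omega_1$-psh $u$. It follows that
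\begin{equation}\label{eq:tian}
I_s(u)\leq\int(\sup u-u)\MA_s(u)\leq C\,(\Ent(\MA_s(u)|\mu_0)+1),
\end{equation}
and the same holds on $B$ with $\nu_0$ in place of $\mu_0$.

Up to a constant, the Mabuchi functional of $(X,\omega_s)$ is
$$\M_s(\phi)=\Ent(\MA_s(\phi)|\mu_0)+\lambda J_{s,\omega_X}(\phi)+J_{s,\eta}(\phi).$$
On the base we define
\begin{align*}
\M_\pi(\psi)&=\Ent(\MA_B(\psi)|\nu_0)+J_{B,\eta+\lambda\beta}(\psi),\\
\M_\alpha(\psi)&=\Ent(\MA_B(\psi)|\MA_B(0))+J_{B,\eta+\lambda\beta}(\psi).
\end{align*}
Other choices of reference data change these by bounded amounts, and $\M_\alpha$ is the twisted Mabuchi functional for any smooth twist in the class $\alpha$.

\begin{definition}
A functional $\Phi$ on smooth K\"ahler potentials is \emph{coercive relative to $T$} if there are $\xi\in\mft$, $\sigma>0$ and $C$ such that $\Phi+E^\xi\geq\sigma I^T-C$ on invariant potentials. Here $I^T(u)=\inf_{g\in T^\C}I(g\cdot u)$, where $\omega_{g\cdot u}=g^*\omega_u$. For trivial $T$ we say that $\Phi$ is \emph{coercive}.
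\end{definition}

By Lemma \ref{lem:density} we have $\M_\pi\leq\M_\alpha+C$. If the fibres are slc, then \eqref{eq:legendre} also gives $\M_\pi\geq\M_\alpha-\epsilon\Ent(\MA_B(\cdot)|\MA_B(0))-C_\epsilon$ for every $\epsilon>0$. This entropy is at most $\M_\alpha+C(I_B+1)$. So for slc fibres, $\M_\pi$ is coercive if and only if $\M_\alpha$ is.

We recall three facts about a torus acting with finite kernel. Write $g_\zeta=\exp(J\zeta)$ for $\zeta\in\mft$. First, along $t\mapsto g_{t\zeta}\cdot u$ the Mabuchi functional is affine, and $E^\xi$ is affine with slope a fixed non-zero multiple of $\langle\xi,\zeta\rangle=\int h_{\xi,0}h_{\zeta,0}\MA(0)$. Second, there is therefore a unique $\xi$, the extremal field, for which the Mabuchi functional plus $E^\xi$ is $T^\C$-invariant. Third,
\begin{equation}\label{eq:proper}
|\zeta|\leq C\,(I(g_\zeta\cdot0)+1),
\end{equation}
because Aubin's $J$-functional of $g_\zeta\cdot0$ is convex in $\zeta$ and vanishes only at $0$.

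\begin{theorem}[\cite{CC,he,HL,DJL}]\label{thm:existence}
If the Mabuchi functional of a K\"ahler class is coercive relative to $T$, then the class contains an extremal metric, which is cscK if $T$ is trivial.
\end{theorem}

For non-trivial $T$, the references take $T$ to be a maximal Hamiltonian torus. This is automatic: in a new direction of a larger torus the functional would be affine, while $I^T$ would tend to infinity at both ends by \eqref{eq:proper}.

Finally, for $b\in B^o$ let $\mu_{0,b}$ be the conditional measure of $\mu_0$ on $X_b$. The Mabuchi functional of $X_b$ is $\Ent(\MA_b(\cdot)|\mu_{0,b})+\lambda J_{b,\omega_X}$.

\begin{definition}\label{def:uniform}
For $\lambda<0$, the smooth fibres are \emph{uniformly coercive} if there are $\delta>|\lambda|$ and $C$ such that $\Ent(\MA_b(u)|\mu_{0,b})\geq\delta J_{b,\omega_X}(u)-C$ for all $b\in B^o$ and all K\"ahler potentials $u$ on $X_b$.
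\end{definition}

Suppose $B$ is a curve and every fibre is a klt K\"ahler--Einstein Fano variety with finite automorphism group. Then this condition follows from \eqref{eq:legendre} and the uniform Moser--Trudinger inequality of Pan--Trusiani \cite{PT}.

\section{Estimates across the singular fibres}\label{sec:estimates}

\subsection{Potentials from the base}
We write $Q_w=\omega_B+dd^cw$ for a function $w$ on $B$. Flatness enters through the following inequalities of Chern--Levine--Nirenberg type.

\begin{lemma}\label{lem:cln}\leavevmode
\begin{enumerate}[(i)]
\item Every closed positive current $R$ of bidimension $(m+1,m+1)$ on $X$ satisfies $\int R\wedge\omega_X^{m+1}\leq C\int R\wedge\omega_X^m\wedge\omega_B$.
\item If $w_0,\dots,w_{n-k}$ are smooth $\omega_B$-psh functions of size at most $K$, with $K\geq1$ and $0\leq k\leq n$, then
$$\int_X|w_0|\,\omega_X^{m+k}\wedge Q_{w_1}\wedge\dots\wedge Q_{w_{n-k}}\leq CK.$$
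\end{enumerate}
\end{lemma}

\begin{proof}
Let $\rho_i$ be a partition of unity on $B$ subordinate to the $U_i$. By \eqref{eq:local},
$$\int R\wedge\omega_X^{m+1}=\sum_i\int R\wedge g_iS_i\wedge dd^c\rho_i,$$
which gives (i).

For (ii) we may normalise $\sup w_j=-1$. Let $w\leq-1$ be the average of the $w_j$, put $\Theta=\omega_B+Q_w$, and set $a_k=\int|w|\,\omega_X^{m+k}\wedge\Theta^{n-k}$. It suffices to bound $a_k$, and $a_0=O(K)$. For $k<n$ put $R=\omega_X^k\wedge\Theta^{n-k-1}$. Then
$$a_{k+1}=-\sum_i\int g_iS_i\wedge dd^c(\rho_iw)\wedge R,\qquad\pm dd^c(\rho_iw)\leq C(|w|\Theta+dw\wedge d^cw).$$
Since $\int dw\wedge d^cw\wedge\omega_X^m\wedge R=\int|w|\,dd^cw\wedge\omega_X^m\wedge R\leq a_k$, we obtain $a_{k+1}\leq Ca_k$.
\end{proof}

The leading parts of $E_{s,\omega_X}$ and $\frac msE_s$ cancel on potentials from the base, so we introduce
$$F_s=E_{s,\omega_X}-\frac msE_s.$$

\begin{lemma}\label{lem:pullback}
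Let $K\geq1$, and let $w,w'$ be smooth $\omega_B$-psh functions of size $O(K)$. For fixed $\xi$, each of
$$\int_Xw\MA_s(w'),\quad I_s(w,w'),\quad E_s(w),\quad J_{s,\eta}(w),\quad E_s^\xi(w)$$
differs from the corresponding quantity on $B$ by $O(sK)$. Moreover
$$F_s(w)=E_{B,\beta}(w)+O(sK+1),\qquad c_{s,\omega_X}=\frac ms+c_{B,\beta}+O(s).$$
In particular, $I_s(w)+1$ and $I_B(w)+1$ are uniformly comparable.
\end{lemma}

\begin{proof}
For $Q=Q_{w'}$, put $\omega'=Q+s\omega_X$ and $P_k=\binom N{m+k}s^{m+k}\omega_X^{m+k}\wedge Q^{n-k}$ for $0\leq k\leq n$. Then
\begin{equation}\label{eq:expand}
\begin{gathered}
\omega'^N=\sum_kP_k,\qquad NQ\wedge\omega'^{N-1}=\sum_k(n-k)P_k,\\
Ns\,\omega_X\wedge\omega'^{N-1}=\sum_k(m+k)P_k.
\end{gathered}
\end{equation}
Let $V_s$ and $V_B$ be the volumes of $\omega_s$ and $\omega_B$. The number $\kappa_s=V_s^{-1}\int P_0$ lies in $(0,1]$ and equals $1+O(s)$. By \eqref{eq:beta},
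\begin{equation}\label{eq:push}
\frac{\pi_*P_0}{V_s}=\kappa_s\frac{Q^n}{V_B},\qquad\frac{\pi_*P_1}{V_s}=s\kappa_s\frac{n(\beta+dd^cf)\wedge Q^{n-1}}{V_B}.
\end{equation}
Lemma \ref{lem:cln}(ii) gives $V_s^{-1}\int|w|P_k=O(s^kK)$. This proves the claim for the first two quantities.

For $E_s$, $J_{s,\eta}$ and $E^\xi_s$, integrate the differentials along $w'=tw$ for $0\leq t\leq1$, keeping only the terms with $k=0$. For $J_{s,\eta}$ one factor of $Q$ is replaced by $\eta$. For $E_s^\xi$ we use that the Hamiltonians of $\omega'$ and $Q$ differ by $O(s)$.

The differential of $F_s$ is $(sV_s)^{-1}\sum_kkP_k$. The terms with $k\geq2$ contribute $O(sK)$. The term with $k=1$ contributes $\kappa_sE_{B,\beta}(w)+O(1)$, because $\int w\,dd^cf\wedge Q^{n-1}=\int f\,dd^cw\wedge Q^{n-1}$ is bounded. The total mass of this differential is $c_{s,\omega_X}-m/s$, which gives the expansion of $c_{s,\omega_X}$.
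\end{proof}

\subsection{A supersolution of the J-equation}
At a smooth point of a fibre, the trace of $\omega_X$ with respect to $\rho\omega_B+\omega_X$ tends to $m$ as $\rho\to\infty$. At a critical point of $\pi$ it is at least $m+1$. We repair this using Gao Chen's theorem \cite[Theorem 1.1]{gchen}, which reads as follows. Let $\chi,\Omega$ be K\"ahler forms on $X$ and let $c=N[\chi][\Omega]^{N-1}/[\Omega]^N$. Suppose there is an $\epsilon>0$ such that
$$\int_Z(c\,\Omega^p-p\,\chi\wedge\Omega^{p-1})\geq\epsilon\int_Z\Omega^p$$
for all subvarieties $Z$ of dimension $1\leq p<N$. Then some K\"ahler form $\Omega'\in[\Omega]$ solves $\Lambda_{\Omega'}\chi=c$.

\begin{proposition}\label{prop:super}
There is a constant $A$ such that, for all large $\rho$, there is a K\"ahler form $\Omega_\rho=\rho\omega_B+\omega_X+dd^cf_\rho$ with $\Lambda_{\Omega_\rho}\omega_X\leq m+A/\rho$.
\end{proposition}

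\begin{proof}
Take $\Omega=\rho\omega_B+\omega_X$ and $\chi=\omega_X+a\omega_B$, with $0<a\leq\rho$ to be chosen. For a subvariety $Z$ of dimension $p$, put $z_j=\binom pj\rho^{p-j}H^j\cdot L^{p-j}\cdot Z\geq0$. Then
$$\int_Z\Omega^p=\sum_jz_j,\qquad p\int_Z\chi\wedge\Omega^{p-1}=\sum_je_jz_j,\qquad e_j=j+\frac a\rho(p-j).$$
Note that $e_j$ is non-decreasing in $j$, and is at most $N$ for $j\leq p$.

For $j>m$, apply Lemma \ref{lem:cln}(i) to $[Z]\wedge\omega_X^{j-m-1}\wedge\omega_B^{p-j}$. This gives $z_j\leq C_1z_{j-1}/\rho$, with $C_1$ independent of $Z$. So for $\rho\geq2C_1$ we have $\sum_{j>m}z_j\leq2C_1z_m/\rho$.

For $Z=X$ we have $z_j=0$ when $j<m$, and hence
$$m+\frac{an}\rho\leq c\leq m+\frac{an+2nC_1}\rho.$$
For $p<N$ it follows that $c-e_j\geq a/\rho$ when $j\leq m$, and that $c-e_j\geq-n$ when $j>m$. Choosing $a=4nC_1$, we find
$$\sum_j(c-e_j)z_j\geq\frac a\rho\sum_{j\leq m}z_j-\frac{2nC_1}\rho z_m\geq\frac a{4\rho}\sum_jz_j.$$
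Gao Chen's theorem gives $\Omega_\rho$ with $\Lambda_{\Omega_\rho}\omega_X\leq\Lambda_{\Omega_\rho}\chi=c$.
\end{proof}

\subsection{The fibrewise maximum}
For a continuous function $u$ on $X$, put $\bar u(b)=\max_{X_b}u$. This is continuous, as $\pi$ is open and proper.

\begin{lemma}\label{lem:envelope}
Let $\phi$ be a smooth $\omega_s$-psh function with $\sup\phi=0$. There is a smooth $\omega_B$-psh function $v$ on $B$ with
$$\bar\phi\leq v\leq\bar\phi+Cs(1+|\bar\phi|).$$
If $\phi$ is $T$-invariant, $v$ can be taken $T$-invariant.
\end{lemma}

\begin{proof}
Over $U_i$, the function $\phi+sg_i$ is $p_i^*(s\omega_{FS}+\omega_B)$-psh. Its maximum over the fibres of $p_i$ is continuous on $\pr^m\times U_i$. It is $(s\omega_{FS}+\omega_B)$-psh off the branch locus, hence everywhere. Taking the maximum over $\pr^m$ gives a continuous $\omega_B$-psh function $\Psi_i$ on $U_i$ with $|\Psi_i-\bar\phi|\leq C_0s$.

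Fix smooth functions $t_i:B\to[-1,0]$, equal to $-1$ near $B\setminus U_i$, whose zero sets cover $B$. Set $\Psi(b)=\max_{U_i\ni b}(\Psi_i+3C_0st_i)(b)$. The $i$-th term does not attain the maximum near $\partial U_i$. Hence $\Psi$ is continuous, and for some $C_1$,
$$|\Psi-\bar\phi|\leq C_1s,\qquad dd^c\Psi\geq-(1+C_1s)\omega_B.$$
By Richberg's theorem we may take $\Psi$ smooth, after increasing $C_1$. Then $v=(\Psi+C_1s)/(1+C_1s)$ has the required properties, as does its average over $T$ in the invariant case.
\end{proof}

The next estimate is where connectedness of the fibres is used. Its exponent is independent of $r$. Related bounds for irreducible fibres over a disc appear in \cite{DGG}. The reduction to sections of a fixed line bundle follows Demailly's treatment of Tian's invariant \cite[Appendix A]{CS}.

\begin{proposition}\label{prop:skoda}
There is an $a>0$ such that, for every $r\geq1$ and every smooth $(r\omega_B+\omega_X)$-psh function $u$,
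$$\int_Xe^{a(\bar u-u)}d\mu_0\leq C_r,$$
where $C_r$ is independent of $u$.
\end{proposition}

\begin{proof}
We use the following form of the Ohsawa--Takegoshi theorem \cite{demailly}. For $k$ large there is a constant $C$ such that, for every line bundle $M$ with a smooth semipositive metric and every $x\in X$, some section $\sigma$ of $M+(k-1)H$ satisfies $0<\int|\sigma|^2d\mu_0\leq C|\sigma(x)|^2$. Fix such a $k$, so large that $W=\pi_*(kH)$ is a vector bundle with fibres $H^0(X_b,kH)$.

Equip $L$ and $H$ with metrics of curvature $\omega_B$ and $\omega_X$. Let $\sigma_j$ be an orthonormal basis of $H^0(X,\lceil r\rceil L+kH)$ for the norm $\int|\sigma|^2e^{-u}d\mu_0$, and put $w=\log\sum|\sigma_j|^2$. The theorem gives $w\geq u-C$, while $\int e^{w-u}d\mu_0$ is the dimension of this space. Since
$$\bar u-u\leq(\bar w-w)+(w-u)+C,$$
by Cauchy--Schwarz it suffices to bound $\int e^{a(\bar w-w)}d\mu_0$ for some $a$ independent of $r$. We do so over each $U=U_i$.

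For $b\in U$, let $x_b$ be a maximum point of $w$ on $X_b$. Choose a unit linear combination of the $\sigma_j$ whose squared norm at $x_b$ is $e^{w(x_b)}$. Restricting it to $X_b$ and rescaling, we obtain $\sigma_b\in H^0(X_b,kH)$ with
$$\max_{X_b}|\sigma_b|=1,\qquad|\sigma_b|^2\leq e^{w-\bar w}\ \text{ on }X_b.$$

Let $e$ be the degree of $p$. Taking products over the fibres of $p$ defines a holomorphic map $\Nm:W|_U\to H^0(\pr^m,\scO(ke))$, homogeneous of degree $e$. For $b\in B^o$ the fibre $X_b$ is irreducible, so $\Nm$ does not vanish on $W_b\setminus\{0\}$. Let $h$ be a non-zero section of a line bundle on $B$ vanishing on $B\setminus B^o$. By the Nullstellensatz there is a $q$ such that $\|\Nm\sigma\|\geq C^{-1}|h(b)|^q\|\sigma\|^e$ for $\sigma\in W_b$.

Thus, where $h(b)\neq0$, the polynomial $\hat\sigma_b=\Nm\sigma_b/\|\Nm\sigma_b\|$ satisfies
$$|\sigma_b(x)|\geq C^{-1}|\Nm\sigma_b(p(x))|\geq C^{-1}|h(b)|^q\,|\hat\sigma_b(p(x))|.$$
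For small $a'>0$, the integral of $|\hat\sigma|^{-2a'}$ over $\pr^m$ is bounded uniformly in the unit polynomial $\hat\sigma$, and $|h|^{-2qa'}$ is integrable on $B$. Integrating first over $\pr^m$, we conclude that
$$\int_{\pi^{-1}(U)}e^{a'(\bar w-w)}\,p^*(\omega_{FS}^m\wedge\omega_B^n)\leq C.$$
The measure here is comparable to $|\mathrm{Jac}\,p|^2\mu_0$, and a small negative power of $|\mathrm{Jac}\,p|$ is integrable. H\"older's inequality gives the required bound against $\mu_0$, with a smaller exponent.
\end{proof}

\section{Comparison with the base}\label{sec:comparison}

Let $\phi$ be a smooth $T$-invariant K\"ahler potential for $\omega_s$ with $\sup\phi=0$. Put $\mu=\MA_s(\phi)$ and $\nu=\pi_*\mu$, and let $\mu_b$ be the conditional measures of $\mu$ for $b\in B^o$. The \emph{vertical entropy} and \emph{vertical energy} of $\phi$ are
\begin{align*}
\scV(\phi)&=\Ent(\mu|\mu_0)-\Ent(\nu|\nu_0)=\int_B\Ent(\mu_b|\mu_{0,b})\,d\nu\geq0,\\
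\scE(\phi)&=\int_B\Big(E_b(\phi/s)-\int_{X_b}(\phi/s)\,d\mu_b\Big)d\nu.
\end{align*}
The measure $\nu$ need not be smooth, so we approximate it.

\begin{definition}
A smooth $T$-invariant K\"ahler potential $\psi$ on $B$ is \emph{adapted} to $\phi$ if
\begin{enumerate}[(a)]
\item $\int_X(\phi-\psi)\,d\mu=0$;
\item $|\Ent(\MA_B(\psi)|\nu_0)-\Ent(\nu|\nu_0)|\leq1$;
\item $(1+\|\phi\|_\infty+\|\psi\|_\infty)\,\|\MA_B(\psi)-\nu\|\leq s$, in the total variation norm.
\end{enumerate}
\end{definition}

Adapted potentials exist. By Lemma \ref{lem:density}, the density of $\nu$ lies in $L^q$ for some $q>1$. Approximate it in $L^q$ by smooth positive invariant probability densities, and solve the corresponding Monge--Amp\`ere equations by Yau's theorem. The solutions, normalised by (a), are uniformly bounded \cite{kolodziej}. The entropies converge, since $\log G$ lies in every $L^{q'}$ with $q'<\infty$.

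We measure errors against
$$K=\Ent(\mu|\mu_0)+A_s,$$
where $A_s\geq1$ is a large constant depending only on $s$. We write $o(K)$ for a quantity bounded by $\epsilon(s)K$, where $\epsilon(s)\to0$ as $s\to0$ independently of $\phi$ and $\psi$. We shall enlarge $A_s$ finitely many times, so that each constant $C_s$ which arises is at most $sK$.

\begin{proposition}\label{prop:comparison}
Let $\psi$ be adapted to $\phi$, and fix $\xi\in\mft$. Then:
\begin{enumerate}[(i)]
\item $\phi$ and $\psi$ have size $O(K)$, and $I_s(\phi,\psi)=o(K)$;
\item $J_{s,\eta}(\phi)=J_{B,\eta}(\psi)+o(K)$ and $E^\xi_s(\phi)=E^\xi_B(\psi)+o(K)$;
\item $J_{s,\omega_X}(\phi)\geq J_{B,\beta}(\psi)-o(K)$;
\item $J_{s,\omega_X}(\phi)\leq J_{B,\beta}(\psi)+\max(\scE(\phi),0)+o(K)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: from $\phi$ to its fibrewise maximum.} By \eqref{eq:tian}, $\phi$ has size $O(K)$ and $\int|\phi|\,d\mu=O(K)$. Apply Proposition \ref{prop:skoda} to $u=\phi/s$. With \eqref{eq:legendre} it gives $\int(\bar\phi-\phi)\,d\mu=O(sK)$. Hence the function $v\geq\phi$ of Lemma \ref{lem:envelope} satisfies
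\begin{equation}\label{eq:linear}
I_s(\phi,v)\leq\int(v-\phi)\,d\mu=O(sK).
\end{equation}
By \eqref{eq:triangle} and Lemma \ref{lem:pullback}, $v$ has size $O(K)$ both on $X$ and on $B$. Lemma \ref{lem:holder}(i) now shows that every mixed measure $\mu'$ of size $O(K)$ on $(X,\omega_s)$ satisfies
\begin{equation}\label{eq:closeX}
\int(v-\phi)\,d\mu'=O(s^\gamma K).
\end{equation}

\emph{Step 2: from $v$ to $\psi$.} By (b) and \eqref{eq:tian}, $\int(\sup\psi-\psi)\MA_B(\psi)=O(K)$. By (a) and (c), $\int\psi\MA_B(\psi)=O(K)$. So $\psi$ has size $O(K)$. Using (c), Lemma \ref{lem:pullback}, and then Lemma \ref{lem:holder}(i) with \eqref{eq:linear}, we get
$$I_B(v,\psi)=\int_X(v-\psi)(\MA_s(\phi)-\MA_s(v))+O(sK)=O(s^\gamma K).$$
Also $\int(v-\psi)\MA_B(\psi)=\int(v-\phi)\,d\mu+O(s)=O(sK)$. By Lemma \ref{lem:holder}(ii), every mixed measure $\nu'$ of size $O(K)$ on $B$ satisfies
\begin{equation}\label{eq:closeB}
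\int|v-\psi|\,d\nu'=o(K).
\end{equation}

Part (i) follows from \eqref{eq:triangle} and Lemma \ref{lem:pullback}. For (ii), note that $\pm\eta\leq C\omega_s$ and that the Hamiltonian of $\xi$ is uniformly bounded. We pass from $\phi$ to $v$ by \eqref{eq:lip} and \eqref{eq:closeX}, from $X$ to $B$ by Lemma \ref{lem:pullback}, and from $v$ to $\psi$ by \eqref{eq:lip} and \eqref{eq:closeB}.

In the same way $E_s(\phi)=E_B(\psi)+o(K)$, and both $F_s(v)$ and $F_s(\psi)$ equal $E_{B,\beta}(\psi)+o(K)$. Since $J_{s,\omega_X}=F_s-(c_{B,\beta}+O(s))E_s$, it remains to prove that
\begin{equation}\label{eq:goal}
F_s(v)-o(K)\leq F_s(\phi)\leq F_s(\psi)+\max(\scE(\phi),0)+o(K).
\end{equation}

\emph{Step 3: the lower bound.} Consider the polynomials
$$D(t)=E_s(tv)-E_s(t\phi),\qquad\Gamma(t)=F_s(t\phi)-F_s(tv),$$
which have degree at most $N+1$. As $\omega_X\leq s^{-1}\omega_s$, \eqref{eq:lip} and \eqref{eq:closeX} give $D=O(s^\gamma K)$ and $\Gamma=O(s^{\gamma-1}K)$ on $[0,1]$. Norms on polynomials of bounded degree are equivalent, so the derivatives obey the same bounds. By concavity of $E_s$ and \eqref{eq:linear}, we have the better estimate $D(1)\leq CsK$ at the endpoint.

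Put $\rho=s^{-\gamma/2}$ and $t_0=1-\rho s$. Then
\begin{equation}\label{eq:markov}
D(t_0)\leq CsK+C\rho s^{1+\gamma}K\leq C'sK,\qquad|\Gamma(1)-\Gamma(t_0)|\leq C\rho s^\gamma K.
\end{equation}
Take $f_\rho\geq0$ from Proposition \ref{prop:super}, and set $v^*=t_0v+sf_\rho\geq t_0\phi$. The form
$$\omega^*=\omega_s+dd^cv^*=t_0Q_v+s\Omega_\rho$$
dominates $s\Omega_\rho$. So, whatever $v$ is, $\Lambda_{\omega^*}\omega_X\leq s^{-1}(m+A/\rho)$.

Apply Lemma \ref{lem:geodesic} with $u_0=v^*$, $u_1=t_0\phi$ and $\chi=\omega_X$. Here $\dot u\leq0$, so
$$E_{s,\omega_X}(t_0\phi)-E_{s,\omega_X}(v^*)\geq\frac1s\Big(m+\frac A\rho\Big)(E_s(t_0\phi)-E_s(v^*)).$$
By \eqref{eq:lip}, replacing $v^*$ with $t_0v$ costs only a constant $C_s$. Thus $\Gamma(t_0)\geq-\frac A{\rho s}D(t_0)-C_s$. Together with \eqref{eq:markov}, this yields
$$\Gamma(1)\geq-C(\rho^{-1}+\rho s^\gamma)K-C_s=-o(K),$$
which is the first inequality in \eqref{eq:goal}.

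\emph{Step 4: the upper bound.} Let $Q=Q_\psi$ and $\omega'=Q+s\omega_X$. Write $\Delta$ for the value of a functional at $\phi$ minus its value at $\psi$. By \eqref{eq:IJ} and (a), $\Delta E_{s,\omega'}=(N+1)\Delta E_s$. Hence
$$s\,\Delta F_s=(n+1)\Delta E_s-\Delta E_{s,Q}.$$
Apply Lemma \ref{lem:geodesic} with $u_0=\psi$, $u_1=\phi$ and $\chi=Q$. By \eqref{eq:expand},
$$s\,\Delta F_s\leq V_s^{-1}\sum_{k=0}^n(k+1)\int\dot u\,P_k.$$

For $k=0$, use the last part of Lemma \ref{lem:geodesic} on each smooth fibre. With (a) and (c), it bounds this term by
$$\kappa_s\int_B(sE_b(\phi/s)-\psi)\MA_B(\psi)=\kappa_ss\,\scE(\phi)+O(s).$$
For $k\geq1$ we use $\dot u\leq\phi-\psi\leq v-\psi$. By Lemma \ref{lem:cln}(ii), the terms with $k\geq2$ are at most $O(s^2K)$. By \eqref{eq:push} and \eqref{eq:closeB}, the term with $k=1$ is at most $s\cdot o(K)+O(s)$. Dividing by $s$ gives the second inequality in \eqref{eq:goal}.
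\end{proof}

\begin{corollary}\label{cor:comparison}
Suppose that $\lambda\geq0$, or that the smooth fibres are uniformly coercive. There is a $\kappa>0$ such that, whenever $\psi$ is adapted to $\phi$,
$$\M_s(\phi)+E_s^\xi(\phi)\geq\M_\pi(\psi)+E_B^\xi(\psi)+\kappa\scV(\phi)-o(K).$$
\end{corollary}

\begin{proof}
If $\lambda\geq0$, this follows with $\kappa=1$ from (b) and parts (ii) and (iii) of Proposition \ref{prop:comparison}.

If $\lambda<0$, write $\mu_b=\MA_b(u_b)$ using Yau's theorem. By concavity of $E_b$ and Definition \ref{def:uniform},
$$E_b(\phi/s)-\int(\phi/s)\,d\mu_b\leq J_{b,\omega_X}(u_b)\leq\delta^{-1}\Ent(\mu_b|\mu_{0,b})+C.$$
Hence $\scE(\phi)\leq\delta^{-1}\scV(\phi)+C$. Using part (iv) in place of (iii) gives the claim with $\kappa=1-|\lambda|/\delta$.
\end{proof}

\section{Existence and the converse}\label{sec:proofs}

\subsection{Existence of extremal metrics}

\begin{proof}[Proof of Theorem \ref{thm:main}]
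By hypothesis $\M_\pi+E_B^\xi\geq\sigma I_B^T-C$ for some $\xi\in\mft$ and $\sigma>0$. Let $\xi_s\in\mft$ be the extremal field of $(X,[\omega_s])$. When $T$ is trivial, only the last step below is needed.

\emph{Step 1: $\xi_s\to\xi$.} Corollary \ref{cor:comparison} gives $\M_s+E^\xi_s\geq-o(K)$. Apply this to $g_{t\zeta}\cdot0$, along which $\M_s+E_s^{\xi_s}$ is constant. The entropy of this potential is at most $C(|t||\zeta|+1)$, because $\MA_s(0)\leq C\mu_0$ and $g_{t\zeta}^*\mu_0\leq e^{C|t||\zeta|}\mu_0$. Letting $t\to\pm\infty$, we obtain
$$|\langle\xi-\xi_s,\zeta\rangle_s|\leq o(1)|\zeta|.$$
The pairings $\langle\cdot,\cdot\rangle_s$ converge to that of $B$, which is positive definite since the kernel of the action on $B$ is finite. So $\xi_s\to\xi$. By \eqref{eq:lip}, $E_s^{\xi_s}(\phi)=E_s^\xi(\phi)+o(K)$.

\emph{Step 2: normalising in the orbit.} Since $\M_s+E_s^{\xi_s}$ is $T^\C$-invariant, it is enough to bound it from below at potentials $\phi$ with $I_s(\phi)\leq I_s^T(\phi)+1$. Let $\psi$ be adapted to such a $\phi$. We claim that
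\begin{equation}\label{eq:orbit}
I_B(\psi)\leq C\,I_B^T(\psi)+o(K).
\end{equation}
Let $g=g_\zeta$, and let $\psi_g$ be the translate of $\psi$ as a potential on $B$. Its translate as a potential on $X$ is $\psi_g+sf_g$, where $dd^cf_g=g^*\omega_X-\omega_X$ and $\|f_g\|_\infty\leq C|\zeta|$. The quantity $I_s(\cdot,\cdot)$ is invariant under $g$. So \eqref{eq:triangle}, Proposition \ref{prop:comparison}(i) and Lemma \ref{lem:pullback} give
$$I_s(g\cdot\phi)\leq C\,I_B(\psi_g)+Cs|\zeta|+o(K).$$
By \eqref{eq:proper} and \eqref{eq:triangle}, $|\zeta|\leq C(I_B(\psi_g)+I_B(\psi)+1)$, and $I_B(\psi)=O(K)$. Hence
$$I_s(\phi)\leq I_s(g\cdot\phi)+1\leq C\,I_B(\psi_g)+o(K).$$
As also $I_B(\psi)\leq C\,I_s(\phi)+o(K)$, taking the infimum over $g$ proves \eqref{eq:orbit}.

\emph{Step 3: coercivity.} By \eqref{eq:orbit}, and by \eqref{eq:lip} with (b), we have two lower bounds:
\begin{align*}
\M_\pi(\psi)+E_B^\xi(\psi)&\geq\sigma_1I_B(\psi)-o(K),\\
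\M_\pi(\psi)+E_B^\xi(\psi)&\geq\Ent(\nu|\nu_0)-C\,I_B(\psi)-C.
\end{align*}
A suitable convex combination bounds the left side below by $\sigma_2\Ent(\nu|\nu_0)-o(K)$. Here $\sigma_1,\sigma_2>0$ do not depend on $s$. Corollary \ref{cor:comparison} and Step 1 now give
$$\M_s(\phi)+E_s^{\xi_s}(\phi)\geq\min(\sigma_2,\kappa)\Ent(\mu|\mu_0)-o(K).$$
Recall that $K=\Ent(\mu|\mu_0)+A_s$. For small $s$ the error is therefore absorbed, and \eqref{eq:tian} gives
\begin{equation}\label{eq:final}
\M_s+E_s^{\xi_s}\geq\sigma_3I_s^T-C_s,
\end{equation}
with $\sigma_3>0$ independent of $s$. By Theorem \ref{thm:existence}, the class $[\omega_s]=s(rL+H)$ contains an extremal metric.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:metric}]
A twisted cscK metric with K\"ahler twist makes $\M_\alpha$ coercive \cite[Section 4]{CC}. As the fibres are slc, $\M_\pi$ is coercive, and Theorem \ref{thm:main} applies with trivial $T$.
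\end{proof}

\subsection{The converse}

\begin{proof}[Proof of Theorem \ref{thm:converse}]
That (i) implies (ii) is \eqref{eq:final}. Assume (ii), and let $\psi$ be a K\"ahler potential on $B$.

Suppose first that the fibres are slc. Put $\mu_*=V_F^{-1}\omega_X^m\wedge\MA_B(\psi)$. For fixed $s$, solve
$$\MA_s(\phi_\epsilon)=\mu_\epsilon:=(1-\epsilon)\mu_*+\epsilon\mu_0,\qquad\sup\phi_\epsilon=0.$$
The $\phi_\epsilon$ are bounded uniformly in $\epsilon$ \cite{kolodziej}. Moreover $\pi_*\mu_\epsilon=(1-\epsilon)\MA_B(\psi)+\epsilon\nu_0$ has bounded density with respect to $\nu_0$. So for small $\epsilon$, a translate of $\psi$ by a constant is adapted to $\phi_\epsilon$.

Since $E_b(u)\leq V_F^{-1}\int_{X_b}u\,\omega_X^m$, we have $\limsup_{\epsilon\to0}\scE(\phi_\epsilon)\leq0$. By convexity of entropy and the bound $\omega_X^m\wedge\omega_B^n\leq C\mu_0$,
$$\Ent(\mu_\epsilon|\mu_0)\leq\Ent(\mu_*|\mu_0)\leq\Ent(\psi)+C,$$
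where $\Ent(\psi)=\Ent(\MA_B(\psi)|\MA_B(0))$. Thus, for either sign of $\lambda$ and small $\epsilon$, Proposition \ref{prop:comparison} gives
$$\M_s(\phi_\epsilon)\leq\M_\alpha(\psi)+o(K),\qquad I_B(\psi)\leq C\,I_s(\phi_\epsilon)+o(K),$$
with $K\leq\Ent(\psi)+C_s$. By (ii),
$$\M_\alpha(\psi)\geq\sigma'I_B(\psi)-o(1)\Ent(\psi)-C_s,$$
where $\sigma'>0$ is independent of $s$. As $\Ent(\psi)\leq\M_\alpha(\psi)+C(I_B(\psi)+1)$, fixing one small $s$ shows that $\M_\alpha$ is coercive. Hence so is $\M_\pi$.

If instead $\lambda=0$, take $\mu_\epsilon=h_\epsilon\mu_0$. Here the $h_\epsilon$ are smooth positive functions on $B$, normalised to give mass one, which converge boundedly almost everywhere to the bounded function $\MA_B(\psi)/\nu_0$. Then $\Ent(\mu_\epsilon|\mu_0)\to\Ent(\MA_B(\psi)|\nu_0)$. The same argument applies with this entropy, and with $\M_\pi$ in place of $\M_\alpha$.
\end{proof}

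\subsection{Families of hypersurfaces}

\begin{proof}[Proof of Corollary \ref{cor:example}]
A general $X$ is smooth by Bertini's theorem. At any point of $B\times\pr^{m+1}$, the $2$-jet of its equation along $\pr^{m+1}$ can be prescribed freely. The jets which vanish to first order and have Hessian of rank at most one have codimension $m+2+m(m+1)/2$. This exceeds $n+m+1$, so no such jet occurs for general $X$.

Every fibre is therefore a hypersurface of $\pr^{m+1}$, and at each of its singular points the tangent cone is a quadric of rank at least two. Such a quadric has log canonical threshold one. By semicontinuity of the threshold and adjunction, the fibres are slc.

With $H=\scO(1)$, adjunction gives $K_{X/B}=(d-m-2)H+kL$, so $\lambda=d-m-2\geq0$. Since $\pi_*(c_1(H)^{m+1})=k\,c_1(L)$ and $V_F=d$, we find
$$\alpha=t\,c_1(L),\qquad t=\frac{k(m+2)(d-1)}{(m+1)d}>0.$$
Up to a bounded term, $\M_\alpha$ is thus the Mabuchi functional of $(B,L)$ plus $tJ_{B,\omega_B}$. The former is bounded below, because $(B,L)$ is cscK \cite{BB}. Hence $\M_\alpha$ is coercive, and therefore so is $\M_\pi$. Theorem \ref{thm:main} applies with trivial $T$.
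\end{proof}

\end{document}
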